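\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[margin=.9in]{geometry}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lgam}{\ell^{\gamma}_{\downarrow}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}{Remark}[section]

\begin{document}
\title{The critical window for gelation in\\ non-multiplicative coagulation processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the gel forms in the Marcus--Lushnikov process with $N$ initial monomers and kernel $K(x,y)=x^\lambda y+xy^\lambda$, $0<\lambda<1$, which is homogeneous of degree $\gamma=1+\lambda$. We prove that, for an exponent $\theta=\theta(\lambda)\in(2/3,1)$, the transition takes place in a window of width $N^{1-\gamma\theta}$ in which the largest clusters have mass of order $N^\theta$. The rescaled masses converge, as a process, to an eternal coalescent with kernel $K$. This gives an analogue of Aldous' standard multiplicative coalescent for every degree $\gamma\in(1,2)$. We also find the order of the giant cluster from the edge of the window into the supercritical phase. For $\lambda\le1/3$ we show that $\theta$ exceeds the value $2/(1+\gamma)$ given by classical scaling theory.
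\end{abstract}

\section{Introduction}\label{intro}
In the \emph{Marcus--Lushnikov process} \cite{Mar,Lus}, one starts from $N$ clusters of mass one, and any two clusters, of masses $x$ and $y$, merge at rate $K(x,y)/N$. If the kernel $K$ grows fast enough, a positive fraction of the mass passes into very large clusters in bounded time. This is \emph{gelation}. Whether it occurs is by now well understood. After the work of Jeon \cite{Jeon} and of Escobedo, Mischler and Perthame \cite{EMP}, it was shown by Andreis, Iyer and Magnanini \cite{AIM} that homogeneous kernels of degree $\gamma>1$ gel, provided they are bounded below near the diagonal. Fournier \cite{Fou25} has since sharpened their criterion for the limiting Smoluchowski equation.

Much less is known about \emph{how} the gel forms, except when $K(x,y)=xy$. In that case the clusters are the components of the Erd\H os--R\'enyi graph. The transition occupies a window of width $N^{-1/3}$, in which the largest components have size of order $N^{2/3}$, and at distance $\eps\gg N^{-1/3}$ after the critical time the giant has size of order $N\eps$ \cite{Bol,Luc}. Aldous \cite{Ald97} proved that the components in the window converge to the \emph{standard multiplicative coalescent}. Limits of this type have been found for other random graph processes (see, for example, \cite{BBW,RSY}), but in these limits clusters still merge at multiplicative rates.

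Aldous \cite{Ald98,Ald99} asked how this theory extends to other gelling kernels. The results we know of concern times at a fixed distance from the transition. Rezakhanlou \cite{Rez} and the authors of \cite{AIM} give lower bounds on the clusters present after a bounded time. For kernels behaving like $x^\lambda y+xy^\lambda$, Fournier and Lauren\c cot \cite{FL09} show that a single giant carries the mass lost after gelation. Large deviation bounds are obtained in \cite{SS}. Standard coalescents have been constructed for certain non-gelling kernels \cite{Fou06}. We are not aware of any non-multiplicative homogeneous gelling kernel for which the size of the critical clusters, the width of the window, or a scaling limit has been established.

Even the exponents are delicate. Classical scaling theory \cite{HEZ} predicts that clusters of mass $k$ have concentration $k^{-(\gamma+3)/2}$ at the gelation time, which puts the largest one at $N^{2/(1+\gamma)}$. Numerical and asymptotic studies \cite{Lee,EF} indicate instead that the exponent is anomalous, and is not determined by $\gamma$ through dimensional analysis.

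\subsection{Overview of our contribution}
We answer Aldous' question for the kernels
\begin{equation}\label{eq:K}
K(x,y)=x^\lambda y+xy^\lambda,\qquad 0<\lambda<1,\qquad \gamma:=1+\lambda .
\end{equation}
\begin{enumerate}
\item In Theorem~\ref{thm:window} we identify the critical window and prove that the ranked cluster masses converge in it to an eternal coalescent, which we characterise by its entrance law.
\item In Theorem~\ref{thm:outside} we treat the two sides of the window. In particular, we determine the order of the emerging giant.
\item In Theorem~\ref{thm:poisson} we show that, until the window is reached, the entire configuration is close in total variation to a Poisson sample from the Smoluchowski solution, conditioned on its total mass.
\end{enumerate}

The main difficulty is that the Smoluchowski solution blows up at the gelation time, so that Gronwall estimates on the fluctuations lose a power of the distance to that time. Theorem~\ref{thm:poisson} avoids such estimates. It rests on the fact that, for kernels $xf(y)+yf(x)$, the total jump rate is a sum over clusters. This was used by Lushnikov \cite{Lus} and by Buffet and Pul\'e \cite{BP} to obtain a product formula with $N$-dependent weights; see also \cite{GK}. We use the Smoluchowski solution itself as the weight and estimate the defect. We then need the behaviour of this solution near its blow-up. We derive it from a maximum principle for a Wronskian of Laplace transforms, the transforms being of the kind used by Menon and Pego \cite{MP} for the solvable kernels. Finally, a coupling in the spirit of \cite{FL06,FLo} carries the convergence across the window.

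Section~\ref{sec:def} defines the processes, Section~\ref{sec:results} states the results, and Section~\ref{sec:proofs} contains the proofs.

\subsection{Definition of the process and of the gelation time}\label{sec:def}
Fix $\lambda$ and $K$ as in \eqref{eq:K}. Constants denoted by $C$, or implicit in $\lesssim$, $\gtrsim$ and $\asymp$, depend only on $\lambda$ unless stated otherwise. Let $\lgam$ be the space of non-increasing, non-negative sequences $x=(x_i)_{i\ge1}$ with
\[
S(x):=\sum_i x_i^\gamma<\infty,
\]
equipped with the $\ell^\gamma$ distance. Call $x$ \emph{finite} if it has finitely many non-zero entries. The \emph{$K$-coalescent} started from a finite $x$ is the Markov chain in which each unordered pair of clusters merges at rate $K(x_i,x_j)$. We write $\mathcal A$ for its generator. The Marcus--Lushnikov process $L^{(N)}(t)=(L^{(N)}_i(t))_{i\ge1}$ is the $K$-coalescent started from $N$ unit masses and observed at time $t/N$.

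The associated Smoluchowski equation is
\begin{equation}\label{eq:smol}
\dot c_k=\frac12\sum_{i+j=k}K(i,j)c_ic_j-c_k\,(k^\lambda M_1+kM_\lambda),\qquad c_k(0)=\mathbf 1_{k=1},
\end{equation}
where $M_r(t):=\sum_k k^rc_k(t)$. We apply \cite[Theorem~2.1]{Nor} with the sublinear function $\sqrt2\max(x,x^\lambda)$. It gives a unique maximal solution with locally integrable $M_2$, on an interval $[0,t_g)$. This solution has $M_1\equiv1$, and it extends beyond any time $t<t_g$ by at least $1/(2M_2(t))$. Hence $M_2\to\infty$ as $t\uparrow t_g$ if $t_g<\infty$. Testing with $k\min(k,A)^{r-1}$ and using Gronwall's lemma shows that all moments are locally bounded on $[0,t_g)$. Thus, for every $\varphi$ of polynomial growth,
\begin{equation}\label{eq:weak}
\frac{\dd}{\dd t}\sum_k\varphi(k)c_k=\sum_{i,j}ij^\lambda\big(\varphi(i+j)-\varphi(i)-\varphi(j)\big)c_ic_j .
\end{equation}
We measure the approach to $t_g$ by a typical large mass $s$ and a typical system size $n$, and rescale the solution accordingly:
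\[
s(t):=\frac{M_3}{M_2},\qquad n(t):=\frac{M_3^2}{M_2^3},\qquad \mu_t:=n\sum_kc_k\,\delta_{k/s},\qquad m_r(t):=\int x^r\mu_t(\dd x)=\frac{nM_r}{s^r}.
\]
Note that $m_2=m_3=1$ and $s(0)=n(0)=1$.

\section{The critical window of the coagulation process}\label{sec:results}
\subsection{The exponents and the infinite coalescent}
Two preliminary statements provide the objects that appear in the main theorem. The first defines the exponents. Its scaling relations are the ones expected in the physics literature (see \cite{Ley}).

\begin{prop}\label{prop:det}
The time $t_g$ is finite. There exist $\theta\in(2/3,1)$ with $\omega:=\gamma\theta-1>0$, constants $a_1,a_2>0$, and a measure $\mu$ on $(0,\infty)$, such that the following hold.
\begin{enumerate}
\item The function $n$ increases to infinity, and $s\sim a_1n^\theta$ and $t_g-t\sim a_2n^{-\omega}$ as $t\uparrow t_g$.
\item As $t\uparrow t_g$, $x^r\mu_t\to x^r\mu$ weakly as finite measures, for $r=\gamma$ and $r=2$. Moreover $m_r\asymp1$ on $[0,t_g)$ for $r\in[\gamma,4]$.
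\item We have $1/\theta\le2-(1-\lambda)2^\lambda$. In particular $\theta>2/(1+\gamma)$ if $\lambda\le1/3$.
\end{enumerate}
\end{prop}

From now on $\alpha:=1/\theta\in(1,\gamma)$ and $\beta:=(1-\theta)/\omega$. For $u<0$ put $\nu_u:=(a_2/|u|)^{1/\omega}$, and let $\Pi_u$ be the image of $\mu/\nu_u$ under $x\mapsto a_1\nu_u^\theta x$. Consider the centred L\'evy process with L\'evy measure $\Pi_u$ and no Gaussian part, conditioned to vanish at time $1$. Let $B_u$ be the law of its ranked jumps on $[0,1]$. We show in Section~\ref{sec:proof-window} that this is a well-defined law on $\lgam$ for all sufficiently negative $u$.

The second statement is a Feller property. Results of this type are due to Fournier and L\"ocherbach \cite{FLo}; we include a short proof of the form that we use.

\begin{prop}\label{prop:feller}
The law of the $K$-coalescent extends uniquely from finite initial states to a weakly continuous family $(\mathbb P_x)_{x\in\lgam}$ of laws on the Skorokhod space $\mathbb D([0,\infty),\lgam)$. This family is Markov and has no fixed times of discontinuity.
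\end{prop}

An \emph{eternal $K$-coalescent} is a Markov process indexed by $\R$ with these transition laws.

\subsection{Main result: the scaling limit in the window}
Define
\[
X^{(N)}(u):=N^{-\theta}L^{(N)}\big(t_g+uN^{-\omega}\big),\qquad u\ge-t_gN^\omega .
\]
Since $\gamma\theta-1-\omega=0$, this process is exactly a $K$-coalescent.

\begin{thm}\label{thm:window}
There is an eternal $K$-coalescent $X=(X(u))_{u\in\R}$ with the following properties.
\begin{enumerate}
\item For every $v\in\R$, $X^{(N)}$ converges in law to $X$ in $\mathbb D([v,\infty),\lgam)$.
\item For all sufficiently negative $u$, the law of $X(u)$ is within total variation distance $C|u|^{-1/(2\omega)}$ of $B_u$. This determines the law of $X$ among eternal $K$-coalescents.
\item For each $u$, almost surely $\sum_iX_i(u)=\infty$, so that every $X_i(u)$ is positive. As $u\to\infty$, the following random variables are bounded in probability:
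\[
u\,S(X(-u)),\qquad \frac{X_1(u)}{u^{\beta}},\qquad \frac{u^\beta}{X_1(u)},\qquad \int_{u/2}^u\sum_{i\ge2}X_i(v)^\gamma\,\dd v .
\]
\end{enumerate}
\end{thm}

\begin{rmq}
In particular, for each $i$, the mass of the $i$-th largest cluster at time $t_g$, divided by $N^\theta$, converges in law to a positive and finite limit. Item~3 says that $X$ starts from dust at time $-\infty$ and produces a giant as $u\to\infty$. For $\lambda=1$ the corresponding exponents are the random graph values $\theta=2/3$, $\omega=1/3$ and $\beta=1$. For $\lambda\le1/3$, Proposition~\ref{prop:det} shows that the classical prediction $N^{2/(1+\gamma)}$ is too small by a power of $N$.
\end{rmq}

\subsection{Outside the window}
\begin{thm}\label{thm:outside}
For every $\rho>0$ there is $r<\infty$ such that, whenever $rN^{-\omega}\le\eps\le t_g$, each of the following holds with probability at least $1-\rho$:
\begin{enumerate}
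\item $\sum_iL^{(N)}_i(t_g-\eps)^\gamma\le rN/\eps$;
\item $r^{-1}N\eps^\beta\le L^{(N)}_1(t_g+\eps)\le rN\eps^\beta$;
\item $\int_{\eps/2}^{\eps}\sum_{i\ge2}L^{(N)}_i(t_g+v)^\gamma\,\dd v\le rN$.
\end{enumerate}
\end{thm}

If $\eps\gg N^{-\omega}$, then $N/\eps\ll N^{\gamma\theta}$ and $N\eps^\beta\gg N^\theta$. So all clusters are $o(N^\theta)$ before the window. After it, the largest is much bigger than $N^\theta$, while at most times all the others are again $o(N^\theta)$.

Taking $\eps$ fixed identifies the gelation time in the sense of \cite{Jeon,AIM}.

\begin{cor}
If $t<t_g$ and $\psi(N)\to\infty$, then the fraction of the mass in clusters of mass at least $\psi(N)$ at time $t$ tends to zero in probability. If $t>t_g$, then $N/L^{(N)}_1(t)$ is tight. Hence strong gelation occurs, and the strong gelation time is $t_g$.
\end{cor}

Indeed, the fraction in question is at most $S(L^{(N)}(t))/(N\psi(N)^\lambda)$, and $L_1^{(N)}$ is non-decreasing.

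Both theorems rely on the following approximation. Let $(\eta_k)_{k\ge1}$ be independent Poisson variables with means $Nc_k(t)$. Let $Q^{(N)}_t$ be the law of the configuration with $\eta_k$ clusters of mass $k$, conditioned on $\sum_kk\eta_k=N$. Let $P^{(N)}_t$ be the law of $L^{(N)}(t)$.

\begin{thm}\label{thm:poisson}
For all $N$ and all $t<t_g$, we have $\dtv\big(P^{(N)}_t,Q^{(N)}_t\big)\le C\sqrt{n(t)/N}$.
\end{thm}

\begin{rmq}
We have no closed formula for $\theta$, and we prove $\theta>2/(1+\gamma)$ only for $\lambda\le1/3$. The proofs use the exact form \eqref{eq:K} of the kernel and the monodisperse initial state. They do not cover, for example, the kernels $(xy)^{\gamma/2}$.
\end{rmq}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Proposition~\ref{prop:det}}
For $t<t_g$ and $z\ge0$ define
\[
W:=\sum_kc_k(e^{-kz}-1+kz),\quad w:=W',\quad V:=\sum_kk^\lambda c_k(1-e^{-kz}),\quad p:=V',\quad f:=\frac Ww .
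\]
Primes denote derivatives in $z$ and dots derivatives in $t$. All moments are locally bounded and $w'(t,0)=M_2>0$. Therefore these functions, including $f$, are smooth in $z\in[0,\infty)$, and their $z$-derivatives are jointly $C^1$ in $(t,z)$. Note that $p'<0<p''$. By \eqref{eq:weak},
\begin{equation}\label{eq:W}
\dot W=wV,\qquad\text{and hence}\qquad \dot f=Vf'-pf .
\end{equation}
For smooth $F$ with $F(0)=0$ and bounded derivatives, set
\[
\mathcal DF(z):=\frac{\lambda}{\Gamma(1-\lambda)}\int_0^\infty\big(F(z+y)-F(z)-F(y)\big)\frac{\dd y}{y^{1+\lambda}} .
\]
This operator annihilates linear functions and maps $e^{-kz}-1$ to $k^\lambda(1-e^{-kz})$. Consequently
\[
\mathcal DW=V,\qquad \mathcal Dw=p-p(0),\qquad \mathcal D(zw)=zp+\lambda V,\qquad \mathcal D(wV)=\dot V .
\]
The linear operator $\mathcal Bg:=Vg'-pg+\mathcal D(wg)$ thus satisfies
\begin{equation}\label{eq:B}
\mathcal B1=-p(0),\qquad \mathcal Bz=\gamma V,\qquad \mathcal BV=\dot V,\qquad \mathcal Bf=\dot f+V .
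\end{equation}
We also use the differential operator
\begin{equation}\label{eq:T}
\mathcal Tg:=p''g''-p'g'''=(p')^2\big(g''/|p'|\big)',
\end{equation}
which annihilates $1$, $z$ and $V$. Up to sign, $\mathcal Tf$ is the Wronskian of $1,z,V,f$.

\begin{lemma}\label{lem:wronskian}
We have $\Omega:=\mathcal Tf>0$ on $[0,t_g)\times[0,\infty)$.
\end{lemma}
\begin{proof}
At $t=0$ we have $w=1-e^{-z}$ and $|p'|=e^{-z}$. Moreover $f'=1-e^{-z}h$, where $h:=W/w^2=\sum_{j\ge0}w^j/(j+2)$. Since $w'=1-w$,
\[
\frac{f''}{|p'|}=h-h'=\sum_{j\ge0}\frac{(j+1)\,w^j}{(j+2)(j+3)} .
\]
This has a positive derivative, so $\Omega(0,\cdot)>0$.

Fix $T<t_g$. By \eqref{eq:smol}, $c_1(t)\ge e^{-2t}$. As $z\to\infty$, uniformly in $t\le T$,
\[
W=z-M_0+c_1e^{-z}+O(e^{-2z}),\qquad p=c_1e^{-z}+O(e^{-2z}),
\]
and these expansions can be differentiated. They give $f''/|p'|=z-M_0-1+O(ze^{-z})$ and $\Omega/(p')^2=1+O(ze^{-z})$. So $\Omega>0$ for large $z$, uniformly in $t\le T$.

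Suppose that $\Omega$ vanishes somewhere in $[0,T]\times[0,\infty)$. Then it does so at a first time $t_0>0$, at some point $z_0$, and $\Omega(t_0,\cdot)\ge0$. At $(t_0,z_0)$ we have $\dot\Omega\le0$. We also have $V\Omega'=0$ there, because either $z_0$ is an interior minimum, or $z_0=0$ and $V=0$.

Choose constants $b_0,b_1,b_2$ such that $g:=f+b_0+b_1z+b_2V$ satisfies $g=g'=g''=0$ at $(t_0,z_0)$. This is possible since $V''<0$. We have $\mathcal Tg=\Omega$ at all times. Hence $g'''(t_0,z_0)=0$ as well. By \eqref{eq:T}, $g(t_0,\cdot)$ is non-negative on $[z_0,\infty)$ and not identically zero there.

By \eqref{eq:B}, $\dot g-\mathcal Bg$ is a linear combination of $1$ and $V$. Since $g''=g'''=0$ at $(t_0,z_0)$, at this point
\[
\dot\Omega=\mathcal T\dot g=\mathcal T(Vg')-\mathcal T(pg)+\mathcal T\mathcal D(wg).
\]
The first term is $-p'Vg^{(4)}=V\Omega'=0$, and the second vanishes. The function $F:=wg$ is $O((z-z_0)^4)$ near $z_0$ and grows at most linearly. For $j=2,3$, integrating by parts $j$ times gives
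\[
\frac{\Gamma(1-\lambda)}{\lambda}(\mathcal DF)^{(j)}(z_0)=\int_0^\infty\frac{F^{(j)}(z_0+y)}{y^{1+\lambda}}\,\dd y=\frac{\Gamma(\gamma+j)}{\Gamma(\gamma)}\int_0^\infty\frac{F(z_0+y)}{y^{\gamma+j}}\,\dd y>0 .
\]
As $p'<0<p''$, it follows that $\dot\Omega(t_0,z_0)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
\emph{Step 1: the rescaled transform is monotone.} Let $R:=m_{1+\gamma}/m_\gamma$. From \eqref{eq:weak},
\[
\dot M_2=2M_\gamma M_2,\qquad \dot M_3=3(1+R)M_\gamma M_3 .
\]
Thus $\dot n/n=6RM_\gamma$ and $\dot s/s=(1+3R)M_\gamma$. Using $\log n$ as time, this reads
\begin{equation}\label{eq:kappa}
\frac{\dd t}{\dd\log n}=b:=\frac1{6RM_\gamma}=\frac{n}{6m_{1+\gamma}s^\gamma},\qquad \frac{\dd\log s}{\dd\log n}=\kappa:=\frac12+\frac1{6R}.
\end{equation}
Near $z=0$ we have $f=z/2+sz^2/12+O(z^3)$ and $V=M_\gamma(z-Rsz^2/2)+O(z^3)$. So $g:=f-\kappa z+bV$ satisfies $g=g'=g''=0$ at $z=0$. By Lemma~\ref{lem:wronskian} and \eqref{eq:T}, $g>0$ for $z>0$. Since $f\le z$ and $V$ is bounded, letting $z\to\infty$ gives $\kappa\le1$, that is, $R\ge1/3$.

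Let $\hat W(t,y):=nW(t,y/s)$, $\hat w:=\partial_y\hat W$ and $\hat V(t,y):=ns^{-\lambda}V(t,y/s)$. These are the transforms $W,w,V$ of the measure $\mu_t$. By \eqref{eq:W} and \eqref{eq:kappa}, for $y>0$,
\begin{equation}\label{eq:mono}
\frac{\partial\hat W}{\partial\log n}=\hat W-\kappa y\hat w+\frac{\hat w\hat V}{6m_{1+\gamma}}=n\,(wg)(t,y/s)>0 .
\end{equation}
By Fubini's theorem,
\begin{equation}\label{eq:mellin}
\Gamma(-r)\,m_r=\int_0^\infty\frac{\hat W}{y^{1+r}}\,\dd y\quad(1<r<2),\qquad |\Gamma(-1-\gamma)|\,m_{1+\gamma}=\int_0^\infty\frac{y^2/2-\hat W}{y^{2+\gamma}}\,\dd y .
\end{equation}
Hence $m_\gamma$ increases strictly and $m_{1+\gamma}$ decreases, both starting from $1$. Together with $R\ge1/3$, this gives $1\le m_\gamma\le3$ and $1/3\le m_{1+\gamma}\le1$. It also shows that $\kappa$ increases strictly from $2/3$ to a limit $\theta\in(2/3,1]$.

We have $\int_0^{t_g}M_\gamma\,\dd t=\infty$. This follows from $M_\gamma\ge1$ if $t_g=\infty$, and from $M_2\to\infty$ otherwise. Therefore $n\to\infty$.

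\emph{Step 2: the limit profile.} By \eqref{eq:weak}, $\dot M_4=4M_4M_\gamma+6M_3M_{1+\gamma}+4M_2M_{2+\gamma}$. H\"older's inequality gives $m_{2+\gamma}\le m_4^\lambda$, so
\[
\frac{\dot m_4}{M_\gamma}=-6Rm_4+6R+\frac{4m_{2+\gamma}}{m_\gamma}\le-2m_4+6+4m_4^\lambda .
\]
Thus $m_4$ is bounded. By log-convexity and $m_2=m_3=1$, we get $m_r\asymp1$ for $r\in[\gamma,4]$.

The functions $\hat W\le y^2/2$ increase to a limit $W_*$. The probability measures $x^2\mu_t$ have mean one, so they are tight on $[0,\infty)$. Any limit point has Laplace transform $W_*''$, and has no atom at $0$ because $m_\gamma\le3$. Hence $x^2\mu_t\to x^2\mu$ weakly, for a measure $\mu$ on $(0,\infty)$. Monotone convergence in \eqref{eq:mellin} gives $m_\gamma\to\int x^\gamma\mu(\dd x)$, so $x^\gamma\mu_t\to x^\gamma\mu$ weakly too. This proves Item~2.

It follows that $\hat w$ and $\hat V$ converge pointwise to the corresponding transforms $w_*$ and $V_*$ of $\mu$. The middle expression in \eqref{eq:mono} therefore converges, and its limit must be zero because $\hat W$ converges. With $b_*:=\lim1/(6m_{1+\gamma})>0$, we obtain
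\begin{equation}\label{eq:profile}
W_*/w_*=\theta y-b_*V_* .
\end{equation}

\emph{Step 3: the range of $\alpha=1/\theta$.} By \eqref{eq:profile}, $y^{-\alpha}W_*$ is increasing. As $\int_0^\infty W_*y^{-1-\gamma}\dd y<\infty$, this forces $\alpha<\gamma$, that is, $\omega>0$.

By dominated convergence $V_*(y)=o(y)$ as $y\to\infty$, so \eqref{eq:profile} gives $W_*=y^{\alpha+o(1)}$. Fix $r\in(\alpha,\gamma)$. Then $\int x^r\mu(\dd x)<\infty$ by the first formula in \eqref{eq:mellin}, and so $V_*=O(y^{r-\lambda})$. Using \eqref{eq:profile} again, $(\log W_*)'-\alpha/y=O(y^{r-\lambda-2})$, which is integrable at infinity. Hence, for some $A<\infty$,
\begin{equation}\label{eq:A}
\hat W(t,y)\le W_*(y)\le Ay^\alpha\qquad\text{for all }t<t_g,\ y>0 .
\end{equation}

Suppose that $\alpha=1$. Then $w_*\le A$ by convexity of $W_*$. Differentiating \eqref{eq:profile} gives $W_*w_*'/w_*^2=b_*V_*'$. Since $w_*$ is concave, $W_*\ge yw_*/2$, and therefore $w_*'\le2Ab_*V_*'/y$. Integrate this over $y>y_0$, using $1/y\le y_0^{-\lambda}(y-y_0)^{\lambda-1}$:
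\[
\int xe^{-xy_0}\mu(\dd x)\le2Ab_*\Gamma(\lambda)\,y_0^{-\lambda}\int xe^{-xy_0}\mu(\dd x).
\]
The integral is positive and finite, so this is false for large $y_0$. Hence $\theta<1$.

\emph{Step 4: the power laws.} Since $\kappa\le\theta$, the ratio $s/n^\theta$ is non-increasing. On the other hand, \eqref{eq:W} and \eqref{eq:A} give
\[
0<W(0,1)\le W(t,1)=\hat W(t,s)/n\le As^\alpha/n .
\]
So $s/n^\theta$ has a positive limit $a_1$. By \eqref{eq:kappa}, $\dd t/\dd\log n\sim b_*a_1^{-\gamma}n^{-\omega}$. Integrating shows that $t_g<\infty$ and completes Item~1.

\emph{Step 5: Item 3.} If $x+y=1$, then
\[
\frac{K(x,y)(1-x^\gamma-y^\gamma)}{(xy)^\gamma}=(x^{1-\lambda}+y^{1-\lambda})\big(h(x)+h(y)\big),\qquad h(x):=\frac{1-x^\lambda}{1-x}.
\]
The function $h(x)=\lambda\int_0^1(v+(1-v)x)^{\lambda-1}\dd v$ is convex, so this expression is at least $2h(1/2)=4(1-2^{-\lambda})$. By homogeneity and \eqref{eq:weak},
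\[
\dot M_\gamma/M_\gamma\ge2(1-2^{-\lambda})M_\gamma=(1-2^{-\lambda})\dot M_2/M_2 .
\]
Since $M_\gamma\asymp s^{\gamma-\alpha}$ and $M_2\asymp s^{2-\alpha}$, we get $\gamma-\alpha\ge(1-2^{-\lambda})(2-\alpha)$, which is the stated bound. The concave function $(1-\lambda)2^\lambda-1+\lambda/2$ vanishes at $0$ and is positive at $1/3$. So $\alpha<1+\lambda/2$ for $\lambda\le1/3$.
\end{proof}

We record some bounds that hold on all scales below $s$.

\begin{lemma}\label{lem:sizes}
Uniformly in $t<t_g$,
\begin{align}
&\sum_{k>x}kc_k\lesssim x^{1-\alpha},\qquad \sum_{k\le x}k^\gamma c_k\lesssim x^{\gamma-\alpha} &&(x>0),\label{eq:upper}\\
&\sum_{k\le x}k^2c_k\gtrsim\min(x,s)^{2-\alpha} &&(x\ge1).\label{eq:lower}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:A} and $s^\alpha\asymp n$, we have $W(t,z)\lesssim z^\alpha$. Since $e^{-v}-1+v\ge v/e$ for $v\ge1$, taking $z=1/x$ gives the first bound in \eqref{eq:upper}. The second follows by summing over dyadic blocks, as $\gamma>\alpha$.

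For $1/s(t)\le z\le1$, choose $t'\le t$ with $s(t')=1/z$. Both $W$ and $\hat W$ increase in time, so
\[
W(t,z)\ge W(t',z)\ge\hat W(0,1)/n(t')\gtrsim z^\alpha .
\]
For any $\Lambda\ge1$ we also have $W(t,z)\le\frac{z^2}2\sum_{k\le\Lambda/z}k^2c_k+C\Lambda^{1-\alpha}z^\alpha$. Fixing $\Lambda$ large proves \eqref{eq:lower} for $\Lambda\le x\le\Lambda s$, and hence for all $x\ge\Lambda$. For $1\le x\le\Lambda$, use $c_1\ge e^{-2t_g}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poisson}}
We write $\mathbf P$ and $\mathbf E$ for the law of the unconditioned Poisson variables $(\eta_k)$ and its expectation, and we drop the superscript from $P_t$ and $Q_t$. The total mass $\Sigma:=\sum_kk\eta_k$ has mean $N$ and variance $\sigma^2:=NM_2=s^2N/n$.

Since $1-\cos v\gtrsim v^2$ for $|v|\le\pi$, the bound \eqref{eq:lower} gives
\begin{equation}\label{eq:cos}
\sum_{k\le x}c_k(1-\cos k\xi)\gtrsim\xi^2\min(x,s,1/|\xi|)^{2-\alpha},\qquad 0<|\xi|\le\pi,\quad 1\le x\le\infty .
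\end{equation}

\begin{lemma}\label{lem:cond}
There is $\bar\nu>0$ such that, if $n(t)\le\bar\nu N$, then $\mathbf P(\Sigma=N)\gtrsim1/\sigma$. In this case, every $H=\sum_kh(k)\eta_k$ with $h\ge0$ and $\mathbf EH<\infty$ satisfies
\[
\mathbb E_{Q_t}H\lesssim\mathbf EH,\qquad \mathbb E_{Q_t}|H-\mathbf EH|\lesssim(\mathbf{Var}\,H)^{1/2}.
\]
\end{lemma}
\begin{proof}
Suppose $n\le N$. Then $\sigma^2\asymp Ns^{2-\alpha}$ and $\sigma^\alpha\lesssim N$. By \eqref{eq:cos}, the characteristic function of $(\Sigma-N)/\sigma$ is bounded in modulus by $\exp(-\min(\zeta^2,|\zeta|^\alpha)/C)$ for $|\zeta|\le\pi\sigma$. Its exponent differs from $-\zeta^2/2$ by at most $|\zeta|^3NM_3/\sigma^3=|\zeta|^3\sqrt{n/N}$. Also $\sigma\ge\sqrt{N/n}$. Fourier inversion shows that $\sigma\mathbf P(\Sigma=N)\to(2\pi)^{-1/2}$ as $n/N\to0$, which proves the first claim.

Split the Poisson sample into two independent samples of half the intensity, with corresponding sums $H_1,H_2$ and $\Sigma_1,\Sigma_2$. The same Fourier bound gives $\max_j\mathbf P(\Sigma_2=j)\lesssim1/\sigma$. Hence any $F\ge0$ that depends only on the first half satisfies $\mathbf E[F\mid\Sigma=N]\lesssim\mathbf EF$. Apply this to $H_1$ and $|H_1-\mathbf EH_1|$, and use symmetry.
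\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
We may assume $n(t)\le\bar\nu N$. On the finite set of configurations $\eta$ of total mass $N$, the law $Q_t$ is proportional to
\[
q_t(\eta):=\prod_k\frac{(Nc_k(t))^{\eta_k}}{\eta_k!}.
\]
Differentiate this using \eqref{eq:smol}. Let $\eta'$ be obtained from $\eta$ by splitting a cluster of mass $i+j$ into masses $i$ and $j$. For $t>0$ all $c_k$ are positive, and
\[
q_t(\eta')\times(\text{rate of }\eta'\to\eta)=q_t(\eta)\,\frac{\eta_{i+j}}{c_{i+j}}\,\frac{K(i,j)c_ic_j}{1+\mathbf 1_{i=j}} .
\]
So the gain terms in \eqref{eq:smol} contribute exactly the flux into $\eta$. The loss terms contribute $-q_t(\eta)(\sum_kk^\lambda\eta_k+NM_\lambda)$. On the other hand, the total jump rate out of $\eta$ is
\[
\frac1N\sum_kk^\lambda(N-k)\eta_k=\sum_kk^\lambda\eta_k-\frac{S(\eta)}N,\qquad S(\eta)=\sum_kk^\gamma\eta_k .
\]
Let $\mathcal A_N^*$ be the forward generator of $L^{(N)}$. We have shown that $\dot q_t=\mathcal A_N^*q_t-(S/N+NM_\lambda)q_t$. After normalisation,
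\[
\dot Q_t=\mathcal A_N^*Q_t-\frac{S-\mathbb E_{Q_t}S}{N}\,Q_t,\qquad \dot P_t=\mathcal A_N^*P_t,\qquad Q_0=P_0 .
\]
Markov semigroups contract total variation. Duhamel's formula and Lemma~\ref{lem:cond} therefore give
\[
\dtv(P_t,Q_t)\le\frac1N\int_0^t\mathbb E_{Q_v}\big|S-\mathbb E_{Q_v}S\big|\,\dd v\lesssim\int_0^t\sqrt{\frac{M_{2\gamma}(v)}N}\,\dd v .
\]
Now $M_{2\gamma}\asymp s^{2\gamma}/n$ by Proposition~\ref{prop:det}, and $\dd v\asymp s^{-\gamma}\dd n$ by \eqref{eq:kappa}. The last integral is thus at most a constant times $\int_1^{n(t)}(nN)^{-1/2}\dd n\le2\sqrt{n(t)/N}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:feller}}
We repeatedly use that $xy^\lambda\le K(x,y)\le2xy^\lambda$ when $x\ge y$. For $\delta>0$, put $\phi(v):=v\min(1,v/\delta)^\lambda$ and
\[
D(x):=\sum_ix_i^\gamma\mathbf 1_{x_i\le\delta},\qquad G(x):=\sum_i\phi(x_i).
\]
Note that $x_1\le\max(\delta,G)$, that $S\le D+G^\gamma$, and that $G\le\delta^{-\lambda}S$.

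\begin{lemma}\label{lem:dust}
For the $K$-coalescent started from a finite state $x$, and all $T,r>0$,
\[
\mathbb P_x\Big(\sup_{[0,T]}D>1/T\ \text{ or }\ \sup_{[0,T]}G>r\Big)\le e^2\,TD(x)+e^8\,G(x)/r .
\]
\end{lemma}
\begin{proof}
Consider a merger of masses $y\ge y'$. It can increase $D$ only if $y\le\delta$, and then by at most $(y+y')^\gamma-y^\gamma-y'^\gamma\le2y^\lambda y'$. It changes $G$ only if $y'\le\delta$, and then increases it by at most $\phi(y+y')-\phi(y)\le4y'\phi(y)/y$. Multiplying by the rate and summing over pairs gives
\[
\mathcal AD\le2D^2,\qquad \mathcal AG\le8GD .
\]
So $e^{-2t/T}D$ and $e^{-8t/T}G$, stopped when $D$ first exceeds $1/T$, are non-negative supermartingales. The maximal inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:feller}]
We couple two finite coalescents $x,x'$ with a common set of labels, allowing zero masses and no longer ranking them. Write
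\[
\bar x_i:=\max(x_i,x_i'),\qquad \delta_i:=|x_i-x_i'|,\qquad d_i:=\delta_i\bar x_i^\lambda,\qquad d:=\sum_id_i .
\]
The distance $d$ is a particle analogue of the one in \cite{FL06}. Consider a pair of labels with $\bar x_i\ge\bar x_j>0$, ties being broken by label. The pair merges in both systems at the smaller of its two rates. It merges only in the system with the larger rate at the difference of the rates. In a merger, label $i$ receives the total mass and label $j$ receives zero.

A joint merger has rate at most $2\bar x_i\bar x_j^\lambda$. It increases $d$ by at most
\[
(\delta_i+\delta_j)(\bar x_i+\bar x_j)^\lambda-d_i-d_j\le\delta_i\bar x_i^{\lambda-1}\bar x_j+\delta_j\bar x_i^\lambda .
\]
A merger in one system only increases $d$ by at most
\[
(\delta_i+\bar x_j)(\bar x_i+\bar x_j)^\lambda-d_i+\bar x_j^\gamma\le4\bar x_i^\lambda\bar x_j .
\]
Since $|x_i^\lambda-x_i'^\lambda|\le\delta_i\bar x_i^{\lambda-1}$, its rate is at most $2\delta_i\bar x_j^\lambda+2\delta_j\bar x_i\bar x_j^{\lambda-1}$. Altogether, the pair contributes at most $10(d_i\bar x_j^\gamma+d_j\bar x_i^\gamma)$ to the drift of $d$. The total drift is therefore at most $10(S(x)+S(x'))\,d$.

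Ranking contracts the $\ell^\gamma$ distance, so the ranked processes $Y,Y'$ satisfy $\|Y-Y'\|_\gamma^\gamma\le d$. Initially $d\le\|x-x'\|_\gamma\|\bar x\|_\gamma^\lambda$, by H\"older's inequality. The maximal inequality now gives, for all $\eps,r,T>0$,
\begin{equation}\label{eq:couple}
\mathbb P\Big(\sup_{[0,T]}\|Y-Y'\|_\gamma^\gamma>\eps\Big)\le\mathbb P_x\Big(\sup_{[0,T]}S>r\Big)+\mathbb P_{x'}\Big(\sup_{[0,T]}S>r\Big)+\frac{e^{20rT}}\eps\|x-x'\|_\gamma\|\bar x\|_\gamma^\lambda .
\end{equation}

Let finite states $x^{(j)}$ converge to $x\in\lgam$. Then $\sup_jD(x^{(j)})\to0$ as $\delta\to0$. By Lemma~\ref{lem:dust}, $\sup_{[0,T]}S$ is tight under the laws $\mathbb P_{x^{(j)}}$. By \eqref{eq:couple}, these laws form a Cauchy sequence in the Prokhorov metric. We define $\mathbb P_x$ as their limit. Interlacing two sequences shows that the limit depends only on $x$, and a diagonal argument shows that it is continuous in $x$. Uniqueness holds because finite states are dense.

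The approximation \eqref{eq:couple} is uniform in time, and finite chains have no fixed discontinuities, so neither does $\mathbb P_x$. Hence the finite-dimensional distributions are continuous in $x$, and the Markov property passes to the limit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:outside}}
\begin{proof}
We omit the superscript $N$. By Proposition~\ref{prop:det}, uniformly in $\eps\in(0,t_g]$, at time $t_g-\eps$ we have
\[
n\asymp\eps^{-1/\omega},\qquad s\asymp\eps^{-\theta/\omega},\qquad M_\gamma\asymp1/\eps .
\]
Fix a small $\chi\in(0,1)$; we choose $r$ large afterwards. At the times $t_g-\eps$ and $t_g-\chi\eps$ we have $n/N\lesssim(\chi r)^{-1/\omega}$. For large $r$, Lemma~\ref{lem:cond} therefore applies at these times. By Theorem~\ref{thm:poisson}, we may also replace $P_t$ by $Q_t$ at either of them, at a cost that vanishes as $r\to\infty$.

\emph{Item 1.} This follows from $\mathbb E_{Q_{t_g-\eps}}S\lesssim NM_\gamma\lesssim N/\eps$ and Markov's inequality.

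\emph{Item 2, upper bound.} Start at time $t_g-\eps$ and take $\delta:=(\chi/\eps)^{\theta/\omega}$. Since $\gamma-\alpha=\omega/\theta$, Lemma~\ref{lem:cond} and \eqref{eq:upper} give
\[
\mathbb E_{Q_{t_g-\eps}}D\lesssim N\chi/\eps,\qquad \mathbb E_{Q_{t_g-\eps}}G\lesssim N\delta^{1-\alpha}=N(\eps/\chi)^\beta .
\]
Apply Lemma~\ref{lem:dust} with $T=2\eps/N$. It shows that $G\le rN\eps^\beta$ at time $t_g+\eps$, except with probability $O(\chi+\chi^{-\beta}/r)$. As $\delta\le N\eps^\beta$, the same bound holds for $L_1$.

\emph{Item 2, lower bound.} Start at time $t_g-\chi\eps$, and evaluate $s$ and $n$ at this time. Tag all the mass in clusters of mass at least $s/2$, and let $Z$ be its total. From $m_2=m_3=1$ we get $\int_{x\ge1/2}x^3\mu_t(\dd x)\ge1/2$. As $m_4\lesssim1$, H\"older's inequality gives $\int_{x\ge1/2}x\,\mu_t(\dd x)\gtrsim1$. So $\mathbf EZ\gtrsim sN/n$, while $\mathbf{Var}\,Z\le s^2N/n$. By Lemma~\ref{lem:cond}, except with probability $O(\sqrt{n/N})$,
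\begin{equation}\label{eq:Z}
Z\gtrsim sN/n\asymp N(\chi\eps)^\beta .
\end{equation}

At later times, let $y_i$ be the tagged mass in the $i$-th cluster, and put $\Xi:=\sum_iy_i^{1-\lambda}$. Test functions of this kind are familiar from proofs of gelation \cite{EMP,FL09}. Initially $\Xi\le Z(s/2)^{-\lambda}$. Two clusters with $y_i\ge y_j$ merge at rate at least $y_iy_j^\lambda/N$, and this decreases $\Xi$ by at least $\lambda y_j^{1-\lambda}$. As long as $\max_iy_i\le Z/2$, the drift of $\Xi$ is therefore at most
\[
-\frac\lambda N\sum_{i<j}y_iy_j\le-\frac{\lambda Z^2}{4N}.
\]
Given \eqref{eq:Z}, the expected time until some $y_i$ exceeds $Z/2$ is thus
\[
O\big(Ns^{-\lambda}/Z\big)=O\big(ns^{-\gamma}\big)=O(\chi\eps).
\]
Hence $L_1(t_g+\eps)\gtrsim N(\chi\eps)^\beta$, except with a further probability $O(\chi)$. Choosing $\chi$ small and then $r$ large proves Item~2.

\emph{Item 3.} By Item~2, there is $r'$ such that, with probability at least $1-\rho/2$,
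\[
L_1(t_g+\eps/2)\ge N\eps^\beta/r'\qquad\text{and}\qquad L_1(t_g+\eps)\le r'N\eps^\beta .
\]
The drift of $\log L_1$ is at least
\[
\frac1N\sum_{i\ge2}L_1L_i^\lambda\log\Big(1+\frac{L_i}{L_1}\Big)\ge\frac1{2N}\sum_{i\ge2}L_i^\gamma,
\]
and $L_1$ at most doubles in a jump. On the event that the first inequality holds, run the process from time $t_g+\eps/2$ until $L_1$ exceeds $r'N\eps^\beta$, or until time $t_g+\eps$. By Dynkin's formula, the integral of $\sum_{i\ge2}L_i^\gamma$ over this interval has expectation at most $2N\log(2r'^2)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:window}}\label{sec:proof-window}
We use the following elementary fact twice. Suppose that, for every $\rho>0$, a sequence of laws on a complete separable metric space is eventually within Prokhorov distance $\rho$ of some weakly convergent sequence. Then it is Cauchy, and hence converges.

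\begin{lemma}\label{lem:bridge}
Let $u<0$ satisfy $\nu_u<\bar\nu$, and put $t_N:=t_g+uN^{-\omega}$. Under $Q^{(N)}_{t_N}$, the ranked masses divided by $N^\theta$ converge in law in $\lgam$ to $B_u$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:det}, $n(t_N)/N\to\nu_u$ and $s(t_N)/N^\theta\to a_1\nu_u^\theta$. Moreover, the intensities $\Pi^N:=N\sum_kc_k(t_N)\delta_{k/N^\theta}$ satisfy $x^2\Pi^N\to x^2\Pi_u$ weakly.

Fix $\delta>0$ that is not an atom of $\Pi_u$. Under $\mathbf P$, let $Y^N$ be the ranked sequence of rescaled masses exceeding $\delta$, and let $\Delta^N$ be their sum minus its mean. Then $(Y^N,\Delta^N)$ converges in law to the corresponding pair $(Y,\Delta)$ for a Poisson process with the finite intensity $\Pi_u|_{(\delta,\infty)}$.

The total mass $\Sigma^\delta$ of the other clusters is independent of $Y^N$. The characteristic function of $N^{-\theta}(\Sigma^\delta-\mathbf E\Sigma^\delta)$ converges pointwise to
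\[
\exp\int_{(0,\delta]}(e^{i\zeta x}-1-i\zeta x)\,\Pi_u(\dd x).
\]
By \eqref{eq:cos} with $x=\delta N^\theta$, for large $N$ its modulus is at most $\exp(-\min(\zeta^2,|\zeta|^\alpha)/C_{\delta,u})$ on $|\zeta|\le\pi N^\theta$. So the limit law has a bounded continuous density $\varrho_\delta$, and Fourier inversion gives
\[
\sup_j\Big|N^\theta\,\mathbf P(\Sigma^\delta=j)-\varrho_\delta\big(N^{-\theta}(j-\mathbf E\Sigma^\delta)\big)\Big|\to0 .
\]
The event $\{\Sigma=N\}$ is the event $\{N^{-\theta}(\Sigma^\delta-\mathbf E\Sigma^\delta)=-\Delta^N\}$. Hence, for bounded continuous $F$,
\[
N^\theta\,\mathbf E\big[F(Y^N)\mathbf 1_{\Sigma=N}\big]\to\mathbb E\big[F(Y)\varrho_\delta(-\Delta)\big].
\]
For $F=1$, the limit is the density at $0$ of the L\'evy process at time $1$. It is positive by Lemma~\ref{lem:cond}, since $\sigma\asymp N^\theta$ for fixed $u$. The L\'evy bridge is therefore well defined. Taking ratios shows that, under $Q_{t_N}^{(N)}$, $Y^N$ converges in law to the sequence of its jumps exceeding $\delta$.

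By Lemma~\ref{lem:cond} and \eqref{eq:upper}, the rescaled masses at most $\delta$ contribute $O(\delta^{\gamma-\alpha})$ to the expectation of $S$ under $Q^{(N)}_{t_N}$, uniformly in large $N$. Letting $\delta\to0$ and using the fact above proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
\emph{Items 1 and 2.} Fix $v\in\R$, and let $u<\min(v,0)$ satisfy $\nu_u<\bar\nu$. Let $\tilde X^{(N)}$ be the $K$-coalescent started at time $u$ from the rescaled law $Q^{(N)}_{t_N}$. The process $X^{(N)}$ has the same transition rates. By Theorem~\ref{thm:poisson}, for large $N$ the laws of $X^{(N)}$ and $\tilde X^{(N)}$ on $[u,\infty)$ are therefore within total variation distance
\begin{equation}\label{eq:final}
C\sqrt{\nu_u}=O\big(|u|^{-1/(2\omega)}\big).
\end{equation}
By Lemma~\ref{lem:bridge} and Proposition~\ref{prop:feller}, $\tilde X^{(N)}(v)$ converges in law. Since \eqref{eq:final} is arbitrarily small for $u$ sufficiently negative, $X^{(N)}(v)$ converges in law too.

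Applying Proposition~\ref{prop:feller} again, $X^{(N)}$ converges in $\mathbb D([v,\infty),\lgam)$ to the $K$-coalescent started from this limit. These laws are consistent as $v$ varies, and they define $X$.

Total variation distance is lower semicontinuous under weak convergence, so \eqref{eq:final} gives the bound in Item~2. Two eternal $K$-coalescents satisfying this bound have laws on $[u,\infty)$ within total variation distance $O(|u|^{-1/(2\omega)})$ of each other. Letting $u\to-\infty$ shows that they have the same law.

\emph{Item 3.} Take $\eps=uN^{-\omega}$ in Theorem~\ref{thm:outside}. After rescaling, its three events become
\[
u\,S(X^{(N)}(-u))\le r,\qquad \frac1r\le\frac{X_1^{(N)}(u)}{u^\beta}\le r,\qquad \int_{u/2}^u\sum_{i\ge2}X_i^{(N)}(v)^\gamma\,\dd v\le r .
\]
These are closed conditions, so for $u\ge r$ each holds for $X$ with probability at least $1-\rho$. In particular $X_1(u)\to\infty$ in probability.

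Finally, under $\mathbb P_x$ the largest mass at any given time is almost surely at most $\sum_ix_i$. This is clear for finite $x$, and it follows in general by truncating $x$ and using Proposition~\ref{prop:feller}. Thus $X_1(u)\le\sum_iX_i(v)$ almost surely, for all $u>v$. Letting $u\to\infty$ gives $\sum_iX_i(v)=\infty$ almost surely.
\end{proof}

\end{document}
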